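\documentclass[11pt]{amsart}
\usepackage[left=1.3in,right=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{defi}{Definition}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}

\title{Non-integrability of the pendulum with many links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every $N\ge3$, the planar pendulum with $N$ equal masses and equal links has no complete system of real-analytic first integrals, and that the same is true for almost all masses and lengths. The obstruction comes from the flat of the $\alpha$-function. In the integrable case this flat is a parallelotope, determined by the orbits that leave the hyperbolic fixed point along its eigendirections.
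\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and the main results}

The planar pendulum with $N$ links is a chain of point masses $m_1,\dots,m_N$ joined by weightless rods of lengths $l_1,\dots,l_N$, with the first rod hinged at a fixed point. We ask whether it can be integrable when $N\ge3$. Take the acceleration of gravity equal to one, and let $q_k$ be the angle between the $k$-th rod and the upward vertical. The position of the $i$-th mass and its depth below its highest position are
$$
\zeta_i=\sum_{k\le i}l_ke^{\sqrt{-1}\,q_k},\qquad D_i=\sum_{k\le i}l_k(1-\cos q_k).
$$
The motion on $\T^N=\R^N/2\pi\Z^N$ is governed by the Lagrangian
\begin{equation}\label{pend}
L=T+U,\qquad T=\frac12\sum_{i=1}^Nm_i|\dot\zeta_i|^2,\qquad U=\sum_{i=1}^Nm_iD_i .
\end{equation}
The energy is $H=T-U$, and the upright equilibrium lies on the level $H^{-1}(0)$.

We call the system \emph{integrable} if, on some connected neighborhood of $H^{-1}(0)$, it has real-analytic first integrals $F_1=H,F_2,\dots,F_N$ whose differentials are independent at some point. Liouville integrability with real-analytic integrals is a special case. Our first result concerns the uniform chain.

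\begin{theo}\label{main1}
For every $N\ge3$, the pendulum with $N$ equal masses and $N$ equal lengths is not integrable.
\end{theo}

The upright equilibrium is hyperbolic, with eigenvalues $\pm\lambda_i$, where $0<\lambda_1<\dots<\lambda_N$. We call it \emph{non-resonant} if the $\lambda_i$ are linearly independent over $\Q$. For other masses and lengths we have the following.

\begin{theo}\label{main2}
Let $N\ge3$.
\begin{enumerate}
\item The pendulum is not integrable if its upright equilibrium is non-resonant and
\begin{equation}\label{crit}
\sum_{i=2}^Nm_i\Big(2(l_1+\dots+l_i)^{3/2}-3\big(l_1^{3/2}+\dots+l_i^{3/2}\big)\Big)>0 .
\end{equation}
\item The parameters $(m,l)\in(0,\infty)^{2N}$ for which the pendulum is integrable form a meager set of Lebesgue measure zero.
\end{enumerate}
\end{theo}

Both theorems come from a statement about a general class of mechanical systems on $\T^N$, which contains (\ref{pend}).

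\smallskip
({\bf H}): {\it $L=T+U$ is real-analytic, $2T$ is a Riemannian metric, and $L(-q,-\dot q)=L(q,\dot q)$. The function $U\ge0$ vanishes only at $q=0$, where its Hessian is positive definite.}
\smallskip

We work on the covering space $\R^N$ and call $2\pi\Z^N$ the lattice. An orbit going from the equilibrium over $0$ to the equilibrium over $2\pi k$ is called homoclinic of class $k$. Let $d$ be the distance defined by the Jacobi length $\int2\sqrt{TU}\,dt$, and let $S(q)$ be the $d$-distance from $q$ to the lattice. Mather's $\alpha$-function \cite{M91} of $L$ has minimum $0$, attained on the flat
\begin{equation}\label{flat}
\mathbb F_0=\{c\in\R^N:\ \langle c,2\pi k\rangle\le d(0,2\pi k)\ \text{ for all }k\in\Z^N\}.
\end{equation}

\begin{theo}\label{main3}
Assume {\rm({\bf H})}. If the equilibrium $q=0$ is non-resonant and the system is integrable, then there are a basis $h_1,\dots,h_N$ of $\Z^N$ and numbers $A_1,\dots,A_N>0$ with the following properties.
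\begin{enumerate}
\item $\mathbb F_0=\{c:\ |\langle c,2\pi h_i\rangle|\le A_i,\ i=1,\dots,N\}$.
\item Every non-constant orbit in the unstable manifold is homoclinic and minimizes the action in its class. Its class is $\sum\epsilon_ih_i$ and its action is $\sum|\epsilon_i|A_i$, for some $\epsilon\in\{-1,0,1\}^N$. There is one orbit in each of the classes $\pm h_i$, and it leaves the equilibrium along the eigendirection of $\lambda_i$.
\item $S(\pi k+\pi k')\le S(\pi k)+S(\pi k')$ for all $k,k'\in\Z^N$.
\end{enumerate}
\end{theo}

The idea we start from is due to Cheng \cite{C}, who used it to cross double resonances in the problem of Arnold diffusion. For two degrees of freedom, he observed that the Ma\~n\'e set of a class in $\partial\mathbb F_0$ can fill the torus only if one of the four orbits tangent to the fast eigendirection is semi-static. In this way a finite list of orbits controls the whole boundary of the flat. Theorem \ref{main3} is a form of this principle for integrable systems with any number of degrees of freedom. Cheng then perturbs the potential locally, which is not possible for a given pendulum. We use an inequality and an analytic continuation instead. The inequality says that it costs more to turn all the rods down together than to turn them down in $N$ separate motions, which contradicts (3). The continuation carries property (2) to a chain with a very light last mass, where the fastest orbit can be computed.

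Earlier work on the non-integrability of the pendulum deals mainly with $N=2$, a case we do not discuss. Dullin \cite{D} applied Melnikov's method, and Salnikov \cite{Sa} computed a monodromy group numerically. As explained in \cite{SS}, differential Galois theory is hard to apply because no suitable particular solution is known. Closest to the present paper are the works of Bolotin and Negrini \cite{BN} and of Bolotin and Rabinowitz \cite{BR}. For two degrees of freedom, they derive non-integrability and chaos from inequalities for the Jacobi metric at the maximum of the potential, and they apply this to the double pendulum. Theorem \ref{main3}(3) is a criterion of the same kind in any dimension. The role of the eigendirections for homoclinic orbits of a saddle goes back to Turaev and Shilnikov \cite{TS}. Product structures on singular fibers of integrable systems are described in \cite{LU,Z1} under non-degeneracy conditions on the integrals. We make no such assumption. We know of no earlier proof of Theorem \ref{main1} for any $N\ge3$, or of Theorem \ref{main2}(2).

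The results have limits. A null set of parameters, which contains the resonant ones, is left undecided. We do not exclude the existence of fewer than $N-1$ additional integrals, and we do not treat integrals that are only smooth or meromorphic.

Section 2 studies how the integrals are carried along a homoclinic orbit. Theorem \ref{main3} is proved in Section 3, and Theorems \ref{main1} and \ref{main2} in Section 4.

\section{Homoclinic orbits of the fixed point}

In this section and the next, $L$ satisfies ({\bf H}) and $\varphi^t$ denotes the Hamiltonian flow on $T^*\R^N$.

\subsection{The unstable manifold}
On an orbit of energy zero, the action $\int L\,dt$ equals $\int p\,dq$, $\int2U\,dt$ and the Jacobi length. We use the following standard facts.
\begin{itemize}
\item Closed $d$-balls are compact, and any two points are joined by a shortest path.
\item Away from the lattice, a shortest path is a reparametrized orbit of energy zero. Hence a shortest path between two lattice points is a finite chain of translated homoclinic orbits.
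\item A half-orbit of energy zero with finite action tends to an equilibrium over a lattice point.
\end{itemize}

Suppose that the $\lambda_i$ are distinct and that
\begin{equation}\label{poinc}
\langle n,\lambda\rangle\ne\lambda_j\qquad\text{for all }j\text{ and all }n\in\Z_{\ge0}^N\text{ with }|n|\ge2 .
\end{equation}
This is an open condition, and it holds in the non-resonant case. Put $\Lambda=\mathrm{diag}(\lambda_i)$. By Poincar\'e's linearization theorem, the unstable manifold of the equilibrium over $0$ is the image of an analytic injective immersion
$$
\Phi=(Q,P):\R^N\to T^*\R^N,\qquad \Phi(e^{t\Lambda}\xi)=\varphi^t\Phi(\xi).
$$
The map $\Phi$ is unique once eigenvectors have been chosen, and it depends analytically on parameters (see \cite{CFL}). By uniqueness and ({\bf H}), it is odd. We identify $\xi$ with $\Phi(\xi)$. Let $\Sigma(\xi)$ be the action of the orbit of $\xi$ over $t\le0$. Then $d\Sigma=P\,dQ$, because the unstable manifold is Lagrangian.

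The involution $(q,p)\mapsto(2\pi k-q,p)$ reverses the flow. So the stable manifold of the equilibrium over $2\pi k$ is parametrized by $\eta\mapsto(2\pi k-Q(\eta),P(\eta))$. Consequently, the orbit of $\xi\ne0$ is homoclinic of class $k$ if and only if there is an $\eta$ with
\begin{equation}\label{hom}
Q(\xi)+Q(\eta)=2\pi k,\qquad P(\xi)=P(\eta).
\end{equation}
In that case $\eta$ is unique and the action is $\Sigma(\xi)+\Sigma(\eta)$. Since (\ref{hom}) is symmetric, the orbit of $\eta$ is also homoclinic of class $k$.

For $\epsilon\in\{-1,0,1\}^N\setminus\{0\}$, define the \emph{orthant}
$$
\cO_\epsilon=\{\xi\in\R^N:\ \mathrm{sign}\,\xi_i=\epsilon_i\ \text{ for all }i\}.
$$
Orthants are invariant under the flow. Those of dimension one are the $2N$ half-axes, and each half-axis is a single orbit.

\subsection{Transport along a homoclinic orbit}
From here to the end of Section \ref{sec:product}, the system is non-resonant and integrable. We use the following theorem of Ito \cite{I}; see also \cite{Z2}.

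\smallskip
{\it Suppose that a real-analytic Hamiltonian $H$ has an equilibrium with real eigenvalues $\pm\lambda_i$, where the $\lambda_i$ are linearly independent over $\Q$. Suppose that $F_1=H,F_2,\dots,F_N$ are functionally independent real-analytic integrals near it. Then there are real-analytic symplectic coordinates $(x,y)$ in which every $F_j$ is an analytic function of $I=(x_1y_1,\dots,x_Ny_N)$, and $H=\langle\lambda,I\rangle+O(|I|^2)$.}
\smallskip

We use this chart on a box $|x_i|,|y_i|<2\rho$, and we use its translates at the other lattice points. The local unstable manifold is $\{y=0\}$ and the local stable manifold is $\{x=0\}$. The flow is linear on both. By uniqueness of the linearization, we may assume that $x=\xi$ on the first, and then $y_i$ is a fixed non-zero multiple of $\eta_i$ on the second.

Let $\cC=\{I=0\}$. For $s\in\R^N$, the time-one map of the Hamiltonian $\langle s,I\rangle$ is
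$$
\tau_s(x,y)=(e^{s_i}x_i,\,e^{-s_i}y_i)_{1\le i\le N},
$$
and $\varphi^t=\tau_{t\lambda}$ on $\cC$. We call the orbits of this action on $\cC$ \emph{cells}. A cell is determined by the signs of the coordinates, and its dimension is the number of non-zero coordinates.

Consider a homoclinic orbit of class $k$. Choose a point $z$ on it in the local unstable manifold over $0$. Choose a time $t$ such that $\varphi^t(z)$ is in the local stable manifold over $2\pi k$. Let $G$ be the germ of $\varphi^t$ at $z$, written in the two charts.

\begin{lem}\label{transport}
The germ $G$ maps $\cC$ onto $\cC$. There is a matrix $B\in GL_N(\R)$ with $B\lambda=\lambda$ such that, for small $s$,
\begin{equation}\label{equiv}
G\circ\tau_s=\tau_{Bs}\circ G\qquad\text{on }\cC\text{ near }z .
\end{equation}
In particular, $G$ locally maps cells to cells of the same dimension.
\end{lem}

\begin{proof}
Write $F=f(I)$. As $F$ is invariant, $F=f(I\circ G)$ near $z$. The differentials $dF_j$ are independent on an open dense set. There they span the same space as the $dI_j$, and the same space as the $d(I_j\circ G)$. Hence $\{I_j\circ G,I_n\}=0$ for all $j$ and $n$.

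Let $J=\{i:x_i(z)\ne0\}$. Near $z$ we take as coordinates $\log|x_i|$ and $I_i$ for $i\in J$, together with $x_n$ and $y_n$ for $n\notin J$. An analytic function that commutes with all the $I_n$ does not depend on the variables $\log|x_i|$. Its Taylor series contains $x_n$ and $y_n$ only through their product. Therefore $I\circ G=\Psi(I)$ for an analytic germ $\Psi$ with $\Psi(0)=0$. The same argument applied to $G^{-1}$ shows that $\Psi$ is invertible. So $G$ maps $\cC$ onto $\cC$.

Along $\cC$, the Hamiltonian vector field of $\langle s',I\rangle\circ G$ equals that of $\langle d\Psi(0)^Ts',I\rangle$. This gives (\ref{equiv}) with $B^{-1}=d\Psi(0)^T$. Finally, $H\circ G=H$ gives $d\Psi(0)^T\lambda=\lambda$.
\end{proof}

\begin{lem}\label{orthant}
If one orbit in $\cO_\epsilon$ is homoclinic, then all orbits in $\cO_\epsilon$ are homoclinic, with the same class and the same action.
\end{lem}

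\begin{proof}
Let $z\in\cO_\epsilon$ be as above. The points $\tau_sz$ fill a neighborhood of $z$ in $\cO_\epsilon$. By (\ref{equiv}), their images lie in $\{x=0\}$, so they are homoclinic of the same class. On this neighborhood $\eta$ is an analytic function of $\xi$, and (\ref{hom}) gives
$$
d\big(\Sigma(\xi)+\Sigma(\eta)\big)=P(\xi)\,d\big(Q(\xi)+Q(\eta)\big)=0 .
$$
So the set of points of $\cO_\epsilon$ that are homoclinic with a given class $k$ and a given action $A$ is open.

Let $\xi\in\cO_\epsilon$ be a limit of such points. Then $\Sigma(e^{t\Lambda}\xi)\le A$ for all $t$, so the orbit of $\xi$ is homoclinic. Its neighbors in $\cO_\epsilon$ share its class and its action, which are therefore $k$ and $A$. Thus the set is also closed, and $\cO_\epsilon$ is connected.
\end{proof}

\section{The flat of an integrable system}

\subsection{The orbits along the eigendirections}
If the positive $i$-th half-axis is homoclinic, let $h_i$ be its class and $A_i$ its action. The negative half-axis is then homoclinic of class $-h_i$, with the same action. The next lemma is where the finitely many orbits along the eigendirections take control of all minimal orbits.

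\begin{lem}\label{face}
Suppose that the orbits in $\cO_\epsilon$ are homoclinic of class $k$ and have action $d(0,2\pi k)$. If $\epsilon_i\ne0$, then the $i$-th half-axes are homoclinic, and
$$
A_i+d(2\pi\epsilon_ih_i,2\pi k)=d(0,2\pi k).
$$
\end{lem}

\begin{proof}
The orbits in $\cO_\epsilon$ are shortest paths, so $\Sigma(\xi)+d(Q(\xi),2\pi k)=d(0,2\pi k)$ on $\cO_\epsilon$. By continuity the same holds on the $i$-th half-axis with sign $\epsilon_i$. Hence $\Sigma$ is bounded on this half-axis, which is therefore homoclinic. Now let $|\xi_i|\to\infty$.
\end{proof}

\begin{lem}\label{basis}
All half-axes are homoclinic, the classes $h_1,\dots,h_N$ form a basis of $\Z^N$, and
\begin{equation}\label{l1}
d\Big(0,2\pi\sum k_ih_i\Big)=\sum|k_i|A_i\qquad\text{for all integers }k_i .
\end{equation}
If $\xi$ lies on a half-axis, then the point $\eta$ in $(\ref{hom})$ lies on the same half-axis.
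\end{lem}

\begin{proof}
Let $k\in\Z^N\setminus\{0\}$. A shortest path from $0$ to $2\pi k$ begins with a homoclinic orbit of some class $k'$ and of action $d(0,2\pi k')$. By Lemma \ref{orthant}, we can apply Lemma \ref{face} to the orthant that contains this orbit. With the triangle inequality, we get an index $i$ and a sign such that
$$
A_i+d(\pm2\pi h_i,2\pi k)=d(0,2\pi k).
$$
We repeat the argument with $k\mp h_i$ in place of $k$. The process stops, since each step lowers the distance by one of finitely many positive numbers. So $k$ is a sum of classes $\pm h_i$ of homoclinic half-axes, and their actions add up to $d(0,2\pi k)$.

These classes therefore generate $\Z^N$. There are at most $N$ of them up to sign, so all $N$ occur and they form a basis. We also obtain the inequality $\ge$ in (\ref{l1}). The opposite inequality follows by concatenation.

Let $\xi$ lie on a half-axis. By Lemma \ref{transport}, $\eta$ lies on a half-axis too, and it has the same class as $\xi$. The $2N$ classes $\pm h_i$ are distinct, so the two half-axes coincide.
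\end{proof}

\subsection{The product structure}\label{sec:product}
On each half-axis take the point $z$ with $|x_i|=\rho$, and fix a germ $G$ at $z$ as in Lemma \ref{transport}. By Lemma \ref{basis}, $G(z)$ lies on the $y_i$-axis. We call the coordinates $x_n$ and $y_n$ with $n\ne i$ \emph{transverse}.

\begin{lem}\label{axis}
For each half-axis we have $B=\mathrm{Id}$. On the part of any cell near $z$, the map $G$ multiplies each non-zero transverse coordinate by a positive constant, keeps the other transverse coordinates equal to zero, and replaces $x_i$ by $y_i=\mathrm{const}/x_i$.
\end{lem}

\begin{proof}
Let the half-axis have index $i$ and sign $\epsilon_i$, and let $e_1,\dots,e_N$ be the standard basis of $\R^N$. The maps $\tau_s$ with $s_i=0$ fix $z$. By (\ref{equiv}), the maps $\tau_{Bs}$ fix $G(z)$, so $(Bs)_i=0$.

Differentiate (\ref{equiv}) at $z$ along the linear subspaces that make up $\cC$. These subspaces span the hyperplane $y_i=0$. On it, the subgroup $\{s_i=0\}$ acts with weight $s_n$ on $\partial_{x_n}$ and weight $-s_n$ on $\partial_{y_n}$, for $n\ne i$, and with weight zero on $\partial_{x_i}$. At $G(z)$ the non-zero weights are $\pm(Bs)_n$ with $n\ne i$. The two lists of weights must agree. Hence there is a permutation $\sigma$ of the indices $n\ne i$ such that $Be_n=\pm e_{\sigma(n)}$. If the sign is $+$, then $dG$ takes the directions of $x_n$ and $y_n$ to those of $x_{\sigma(n)}$ and $y_{\sigma(n)}$. If it is $-$, then $dG$ takes them to those of $y_{\sigma(n)}$ and $x_{\sigma(n)}$. The two-dimensional cells adjacent to $z$ are mapped accordingly.

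Fix $n\ne i$ and a sign $\epsilon_n$. Let $\cO$ be the two-dimensional orthant with signs $\epsilon_i$ and $\epsilon_n$.

\emph{The sign of $Be_n$ is $+$.} Otherwise $G$ maps the points of $\cO$ near $z$ into $\{x=0\}$. Then $\cO$ consists of homoclinic orbits of class $\epsilon_ih_i$. Letting $\xi_n\to0$, we see that their action is $A_i=d(0,2\pi h_i)$. Lemma \ref{face} for the index $n$, together with (\ref{l1}), gives $A_n+(A_n+A_i)=A_i$. This is false. The argument applies to every half-axis.

\emph{The permutation is trivial.} Put $j=\sigma(n)$. Take a point of $\cO$ with $|x_i|=\rho$ and with $x_n$ very small. Its image under $G$ has only two non-zero coordinates, $y_i$ and $x_j$, and $x_j$ is very small. Let it flow until $|x_j|=\rho$. At that time $y_i$ is very small, so we can apply the germ attached to the corresponding $j$-th half-axis. By the previous step, this germ takes the point into $\{x=0\}$.

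So $\cO$ is homoclinic of class $\epsilon_ih_i\pm h_j$, where $j\ne i$ and the sign is that of $x_j$. Exchanging the roles of $i$ and $n$ and using Lemma \ref{orthant}, we find that this class also equals $\epsilon_nh_n\pm h_{j'}$ for some $j'\ne n$. As the $h$'s form a basis, $j=n$ and the sign of $x_j$ is $\epsilon_n$.

Thus $Be_n=e_n$ for $n\ne i$, and $B\lambda=\lambda$ gives $Be_i=e_i$. We have also shown that $dG$ multiplies $\partial_{x_n}$ by a positive number. Being symplectic, it does the same to $\partial_{y_n}$. So $G$ preserves the signs of the transverse coordinates on the two-dimensional cells adjacent to $z$. It then does so on all cells adjacent to $z$, since each of them is determined by the two-dimensional cells in its closure. The last assertion now follows because $G$ commutes with the maps $\tau_s$.
\end{proof}

We record the resulting structure in a form that does not mention the integrals.

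\begin{defi}\label{prodtype}
A system satisfying {\rm({\bf H})} and $(\ref{poinc})$ is of product type if there are a basis $h_1,\dots,h_N$ of $\Z^N$, numbers $A_i>0$ and points $a^\epsilon\in\cO_\epsilon$ with the following property. For $\xi\in\cO_\epsilon$, define $\xi^*\in\cO_\epsilon$ by $\xi_i\xi_i^*=(a_i^\epsilon)^2$. Then
\begin{equation}\label{feq}
Q(\xi)+Q(\xi^*)=2\pi h_\epsilon,\qquad P(\xi)=P(\xi^*),\qquad \Sigma(\xi)+\Sigma(\xi^*)=A_\epsilon,
\end{equation}
where $h_\epsilon=\sum\epsilon_ih_i$ and $A_\epsilon=\sum|\epsilon_i|A_i$.
\end{defi}

For example, $N$ uncoupled pendula are of product type, with $Q_i(\xi)=4\arctan\xi_i$ and $a^\epsilon=\epsilon$.

\begin{theo}\label{product}
A non-resonant integrable system satisfying {\rm({\bf H})} is of product type.
\end{theo}

\begin{proof}
Fix $\epsilon$, and let $i_1,\dots,i_r$ be the indices with $\epsilon_i\ne0$. Take a point of $\cO_\epsilon$ with
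$$
|x_{i_1}|=\rho,\qquad |x_{i_j}|=\delta^{K^j}\quad(2\le j\le r),
$$
where $K>\lambda_N/\lambda_1+1$ is fixed and $\delta$ is small. Apply the germ attached to the $i_1$-th half-axis, and then let the point flow until $|x_{i_2}|=\rho$. By Lemma \ref{axis} and the choice of $K$, all coordinates other than $x_{i_2}$ tend to zero with $\delta$. So we can apply the germ attached to the $i_2$-th half-axis, and continue in the same way. At the $j$-th step the orbit follows the half-axis with index $i_j$ and sign $\epsilon_{i_j}$, and the coordinate $x_{i_j}$ is replaced by $y_{i_j}$.

After $r$ steps the point lies in the local stable manifold over $2\pi h_\epsilon$. Its stable coordinate $\eta$ belongs to $\cO_\epsilon$, by the last assertion of Lemma \ref{basis} and because the later steps preserve signs. Every map we have applied commutes with the maps $\tau_s$. Hence the positive numbers $\xi_i\eta_i$, for $\epsilon_i\ne0$, are constant on an open subset of $\cO_\epsilon$. This defines $a^\epsilon$. The first two identities in (\ref{feq}) hold on this open subset, and by analyticity they hold on all of $\cO_\epsilon$.

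It remains to compute the action, which is constant on $\cO_\epsilon$. In the chart we have $p\,dq=y\,dx+dW$ for some function $W$, and $y\,dx$ vanishes along $\cC$. So the action of an orbit segment in $\cC$ is the difference of the values of $W$ at its ends. The other pieces of our orbit have bounded duration and converge to pieces of the half-axes as $\delta\to0$. Therefore the action tends to $A_{i_1}+\dots+A_{i_r}=A_\epsilon$.
\end{proof}

\subsection{Shortest paths in a system of product type}
In this subsection integrability is not assumed.

\begin{pro}\label{cons}
A system of product type satisfies $(\ref{l1})$, and
\begin{equation}\label{half}
S\Big(\pi\sum k_ih_i\Big)=\frac12\sum_{k_i\ \mathrm{odd}}A_i .
\end{equation}
Moreover, the half-orbit that ends at $a^\epsilon$ is a shortest path from the lattice to the point $Q(a^\epsilon)=\pi h_\epsilon$.
\end{pro}

\begin{proof}
By (\ref{feq}), every homoclinic orbit has class $h_\epsilon$ and action $A_\epsilon$ for some $\epsilon$. Shortest paths between lattice points are chains of such orbits, which gives (\ref{l1}).

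Let $k=\sum k_ih_i$ and $n=\sum n_ih_i$. The reflection $q\mapsto2\pi k-q$ is an isometry of $d$, so
$$
2\,d(2\pi n,\pi k)\ge d\big(2\pi n,2\pi(k-n)\big)=\sum|k_i-2n_i|A_i\ge\sum_{k_i\ \mathrm{odd}}A_i .
$$
On the other hand, (\ref{feq}) at $\xi=a^\epsilon$ gives $Q(a^\epsilon)=\pi h_\epsilon$ and $\Sigma(a^\epsilon)=A_\epsilon/2$. Since $S$ is periodic, both remaining assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
By Theorem \ref{product}, the system is of product type. Statement (1) follows from (\ref{flat}) and (\ref{l1}). Statement (2) follows from (\ref{feq}) and (\ref{l1}). The right-hand side of (\ref{half}) is subadditive in $k$, which gives (3).
\end{proof}

\section{Application to the pendulum}

Put $M_k=m_k+\dots+m_N$. The equations of motion of (\ref{pend}) are
\begin{equation}\label{EL}
\sum_{j=1}^NM_{\max(j,k)}\,l_j\big(\cos(q_k-q_j)\,\ddot q_j+\sin(q_k-q_j)\,\dot q_j^2\big)=M_k\sin q_k .
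\end{equation}
Let $X_i=\sum_{k\le i}l_kq_k$, $X_0=0$ and $\kappa_k=M_k/l_k$. In these variables the linearization at $q=0$ is
\begin{equation}\label{lin}
\mathsf m\ddot X=\mathsf KX,\qquad \mathsf m=\mathrm{diag}(m_i),\qquad \langle\mathsf KX,X\rangle=\sum_{k=1}^N\kappa_k(X_k-X_{k-1})^2 .
\end{equation}
So the $\lambda_i^2$ are the eigenvalues of $\mathsf J=\mathsf m^{-1/2}\mathsf K\mathsf m^{-1/2}$. This is a positive definite tridiagonal matrix with negative entries next to the diagonal. Its eigenvalues are therefore simple, and the last component of each eigenvector is non-zero.

\subsection{The uniform chain}

\begin{proof}[Proof of Theorem \ref{main2}(1)]
Turn the $k$-th rod from $0$ to $\pi$ and keep the other rods upright. The Jacobi length of this path is
$$
M_kl_k^{3/2}\int_0^\pi2\sin\frac\theta2\,d\theta=4M_kl_k^{3/2}.
$$
Summing over $k$, we get
\begin{equation}\label{upper}
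\sum_{k=1}^NS(\pi e_k)\le4\sum_{i=1}^Nm_i\big(l_1^{3/2}+\dots+l_i^{3/2}\big).
\end{equation}

For a lower bound, the Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
2\sqrt{TU}\ge\sum_{i=1}^Nm_i\sqrt{2D_i}\,|\dot\zeta_i| .
\end{equation}
Consider any path from the lattice to $\pi(1,\dots,1)$. The integral of the first term in (\ref{CS}) is at least $4m_1l_1^{3/2}$. For the other terms we use $|\dot\zeta_i|\ge|\dot D_i|$ and the fact that $D_i$ goes from $0$ to $2(l_1+\dots+l_i)$. This yields
\begin{equation}\label{lower}
S(\pi(1,\dots,1))\ge4m_1l_1^{3/2}+\frac83\sum_{i=2}^Nm_i(l_1+\dots+l_i)^{3/2}.
\end{equation}
Under (\ref{crit}), the right-hand side of (\ref{lower}) exceeds that of (\ref{upper}). So statement (3) of Theorem \ref{main3} fails, and the pendulum is not integrable.
\end{proof}

For rods of length one, the coefficient of $m_i$ in (\ref{crit}) is $i(2\sqrt i-3)$. It is larger than $-0.344$ for $i=2$, larger than $1.39$ for $i=3$, and positive for all larger $i$. So (\ref{crit}) holds for equal lengths whenever $m_2\le4m_3$. To prove Theorem \ref{main1}, it remains to check non-resonance.

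Let $m_i=l_i=1$. For an eigenvector of (\ref{lin}) with eigenvalue $x=\lambda^2$, put $u_n=X_{N-n}$. Then $u_N=0$ and
$$
(n+1)u_{n+1}=(2n+1-x)u_n-nu_{n-1},\qquad 0\le n<N .
$$
This is the recurrence of the Laguerre polynomials. So the $\lambda_i^2$ are the zeros of the $N$-th Laguerre polynomial, a fact that goes back to Daniel Bernoulli. In monic form this polynomial has integer coefficients and reads
\begin{equation}\label{lag}
x^N-N^2x^{N-1}+\dots+(-1)^NN!\,.
\end{equation}
By a theorem of Schur \cite{Sc}, its Galois group over $\Q$ is the full symmetric group.

\begin{lem}\label{nonres}
For $N\ge3$, the square roots $\lambda_1,\dots,\lambda_N$ of the zeros of $(\ref{lag})$ are linearly independent over $\Q$.
\end{lem}

\begin{proof}
Let $\Gamma$ be the Galois group of $\Q(\lambda_1,\dots,\lambda_N)$. It acts on the $\lambda_i$ by signed permutations, and by Schur's theorem every permutation of the indices occurs. Let $\Gamma$ act on $\Q^N$ by the same signed permutations of the basis vectors. The space of relations
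$$
R=\Big\{r\in\Q^N:\ \sum r_i\lambda_i=0\Big\}
$$
is invariant. So the orthogonal projection $\Pi$ onto $R$ commutes with $\Gamma$.

Suppose that $R\ne0$. Since $R\ne\Q^N$, the matrix $\Pi$ is not scalar. Its diagonal entries are all equal. Its off-diagonal entries all have the same absolute value, which is therefore non-zero. The product $\Pi_{ij}\Pi_{jn}\Pi_{ni}$ is the same for all triples of distinct indices. It follows that
$$
\Pi=\beta\,\mathrm{Id}+\beta'ss^T\qquad\text{with }\beta'\ne0,\quad s\in\{\pm1\}^N .
$$
Hence $\Gamma$ preserves the line $\Q s$, and $R$ is either this line or its orthogonal complement.

Put $w_i=s_i\lambda_i$. Each element of $\Gamma$ permutes the $w_i$ up to a common sign. If $R=s^\perp$, then all the $w_i$ are equal, which is false. So $R=\Q s$, that is, $\sum w_i=0$.

The algebraic integer $\sum_{i<j}w_iw_j$ is fixed by $\Gamma$, so it lies in $\Z$. By (\ref{lag}),
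$$
0=\Big(\sum w_i\Big)^2=N^2+2\sum_{i<j}w_iw_j ,
$$
and therefore $N$ is even. Then $w_1\cdots w_N$ is also fixed by $\Gamma$, so it is an integer, and its square is $N!$. This is impossible: by Bertrand's postulate, some prime divides $N!$ exactly once.
\end{proof}

A change of units reduces any chain with equal masses and equal lengths to the case $m_i=l_i=1$. So Lemma \ref{nonres} and Theorem \ref{main2}(1) prove Theorem \ref{main1}.

\subsection{Continuation in the masses and lengths}
Multiplying all the masses by a constant does not change the motion. We therefore consider the space $\cP$ of parameters $\mu=(m,l)$ with $\sum m_i=1$.

The map $\mu\mapsto\mathsf J$ is an analytic diffeomorphism from $\cP$ onto the set of positive definite tridiagonal matrices with negative entries next to the diagonal. Indeed, $\mathsf K(1,\dots,1)^T=\kappa_1e_1$. So the vector $(\sqrt{m_i})$ is the normalization of $\mathsf J^{-1}e_1$, which has positive entries for any such matrix. The numbers $\kappa_k$, and with them the $l_k$, are then read off from $\mathsf m^{1/2}\mathsf J\mathsf m^{1/2}$.

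We also use the classical inverse spectral theorem for these matrices (see \cite{Mo}). Their eigenvalues, together with the absolute values of the last components of their unit eigenvectors, give an analytic diffeomorphism onto
$$
\{0<\lambda_1^2<\dots<\lambda_N^2\}\times\{w\in(0,\infty)^N:\ |w|=1\}.
$$
Hence $\mu\mapsto\lambda$ is a submersion onto $\{0<\lambda_1<\dots<\lambda_N\}$, and its fibers are connected.

Let $\cP'\subset\cP$ be the open set where (\ref{poinc}) holds. We normalize the eigenvectors by $X_N=1$. Then $\Phi$ and $\Sigma$ are analytic on $\cP'\times\R^N$. Let $\cZ\subset\cP'$ be the set of parameters for which the pendulum is of product type. For $\mu\in\cZ$, the data $h_i$, $A_i$ and $a^\epsilon$ are determined by $\mu$, because $\eta$ in (\ref{hom}) is unique.

\begin{lem}\label{closed}
The set $\cZ$ is closed in $\cP'$, and the data depend continuously on $\mu\in\cZ$.
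\end{lem}

\begin{proof}
Let $\mu_n\in\cZ$ converge to $\mu\in\cP'$. The corresponding distances are uniformly comparable. By Proposition \ref{cons},
$$
d(0,2\pi h_i)=A_i=2S(\pi h_i)\le2\max S .
$$
So along a subsequence the $h_i$ are constant and the $A_i$ converge.

Next we show that the points $a^\epsilon$ stay bounded. On the sphere $|\xi|=1$ the function $\Sigma$ has a positive lower bound, uniformly in $n$. By Proposition \ref{cons}, $S\circ Q=\Sigma$ along the half-orbit that ends at $a^\epsilon$. Hence, once this half-orbit has crossed the sphere, it stays at a definite distance from the lattice, and $U$ is bounded below on it. Since $\dot\Sigma=2U$ and $\Sigma\le\max S$, it reaches $a^\epsilon$ in bounded time.

We may therefore assume that each $a^\epsilon$ converges to a point $\bar a^\epsilon$ in the closure of $\cO_\epsilon$. At the parameter $\mu$ we have $Q(\bar a^\epsilon)=\pi h_\epsilon$. So $\bar a^\epsilon\ne0$, and by (\ref{hom}) with $\eta=\xi$ its orbit is homoclinic of class $h_\epsilon$.

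We claim that $\bar a^\epsilon\in\cO_\epsilon$, and we argue by induction on $\dim\cO_\epsilon$. If the claim fails, then $\bar a^\epsilon$ lies in an orthant $\cO_{\epsilon'}$ of smaller dimension. By the induction hypothesis, the identities (\ref{feq}) for $\epsilon'$ pass to the limit. So the orbit of $\bar a^\epsilon$ has class $h_{\epsilon'}\ne h_\epsilon$, a contradiction.

Thus all the identities (\ref{feq}) pass to the limit, and $\mu\in\cZ$. Continuity follows from the uniqueness of the data.
\end{proof}

\begin{lem}\label{analytic}
Each $\mu_0\in\cZ$ has a neighborhood in which $\cZ$ is the common zero set of a family of analytic functions.
\end{lem}

\begin{proof}
The differential of $\xi\mapsto\xi^*$ at $a^\epsilon$ is $-\mathrm{Id}$. So the identity $P(\xi)=P(\xi^*)$ shows that $dP$ vanishes on the tangent space of $\cO_\epsilon$ at $a^\epsilon$. Since $\Phi$ is an immersion, $dQ$ is injective on that space.

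We can therefore choose $\dim\cO_\epsilon$ components of the equation $Q_\mu(a)=\pi h_\epsilon$ that have a locally unique analytic solution $a^\epsilon(\mu)\in\cO_\epsilon$ for $\mu$ near $\mu_0$. Put $A_i(\mu)=2\Sigma_\mu(a^{e_i}(\mu))$. By Lemma \ref{closed}, a parameter $\mu$ near $\mu_0$ belongs to $\cZ$ if and only if (\ref{feq}) holds with these data and with the basis $h_i$ of $\mu_0$. For each fixed $\xi$, this is a system of analytic equations in $\mu$.
\end{proof}

\subsection{Chains with a light last mass}

\begin{lem}\label{light}
Every fiber of the map $\mu\mapsto\lambda$ in $\cP'$ contains a point that is not in $\cZ$.
\end{lem}

\begin{proof}
Fix $\lambda$ satisfying (\ref{poinc}). In this proof we do not normalize the masses, and we put $m_N=\delta$.

\emph{Step 1: a curve of chains with exponents $\lambda$.} Divide the last equation in (\ref{EL}) by $\delta$. The system then extends analytically to $\delta=0$, where the matrix of coefficients of $\ddot q$ is block triangular and invertible. At $\delta=0$ the first $N-1$ links move as a pendulum in their own right. The exponents of the whole system are those of this shorter chain together with $l_N^{-1/2}$.

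Choose a chain of $N-1$ links with exponents $\lambda_1,\dots,\lambda_{N-1}$, and take $l_N=\lambda_N^{-2}$. At this point the map from the other parameters to the exponents is a submersion, by the inverse spectral theorem for $N-1$ links. By the implicit function theorem, we can let the other parameters depend analytically on $\delta$ so that the exponents remain equal to $\lambda$.

\emph{Step 2: the fastest orbit.} For $\delta>0$, one of the $N$-th half-axes can be written as $q(t)=\Theta(\delta,e^{\lambda_Nt})$. Here $\Theta$ parametrizes the strong unstable manifold, is analytic up to $\delta=0$, and satisfies $\Theta(\delta,0)=0$. We normalize it so that at $\delta=0$
$$
q_1=\dots=q_{N-1}=0,\qquad q_N(t)=4\arctan e^{\lambda_Nt}.
$$
Let $\chi(t)=l_N\sin q_N(t)$ for this limit orbit. Then $\chi>0$ for $t<0$, and $\chi(0)=0$.

For $i<N$ write $X_i=\delta Y_i+O(\delta^2)$. Then $Y=O(e^{\lambda_Nt})$ as $t\to-\infty$. The terms of order $\delta$ in the first $N-1$ equations of (\ref{EL}) give
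$$
\mathsf m\ddot Y=\mathsf KY-\ddot\chi\,e_{N-1},
$$
where $\mathsf m$ and $\mathsf K$ now refer to the shorter chain. Let $v$ satisfy $\mathsf Kv=\lambda_1^2\mathsf mv$ and $v_{N-1}=1$. The function $u=\langle\mathsf mv,Y\rangle+\chi$ satisfies
$$
\ddot u-\lambda_1^2u=-\lambda_1^2\chi,\qquad u=O(e^{\lambda_Nt})\quad\text{as }t\to-\infty .
$$
Since $\lambda_N>\lambda_1$, these conditions determine $u$, and
\begin{equation}\label{miss}
\langle\mathsf mv,Y(0)\rangle=u(0)=-\lambda_1\int_{-\infty}^0\sinh(-\lambda_1t)\,\chi(t)\,dt<0 .
\end{equation}

Let $\delta>0$ be small. For $t\le1$, the angles $q_1,\dots,q_{N-1}$ are $O(\delta)$. The angle $q_N$ stays in $(0,2\pi)$ and equals $\pi$ exactly once, at a time $O(\delta)$. By (\ref{miss}), the other angles are not all zero at that time. So the orbit does not meet $\pi\Z^N$ for $t\le1$.

\emph{Step 3: the contradiction.} Suppose that the pendulum is of product type. By Proposition \ref{cons}, this orbit reaches a point of $\pi\Z^N$, and up to that point it is a shortest path from the lattice. By Step 2, it is therefore a shortest path from the lattice to $q(1)$.

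Put $\theta=4\arctan e^{\lambda_N}\in(\pi,2\pi)$. By the last term in (\ref{CS}), the length of the orbit up to time $1$ is at least
$$
4\delta\,l_N^{3/2}\big(1-\cos(\theta/2)+o(1)\big).
$$
We can also reach $q(1)$ from the lattice point $2\pi e_N$. First turn the last rod back to the angle $q_N(1)$. Then change the other angles by $O(\delta)$; along this second part $U=O(\delta)$. The total length is
$$
4\delta\,l_N^{3/2}\big(1+\cos(\theta/2)+o(1)\big)+O(\delta^{3/2}).
$$
Since $\cos(\theta/2)<0$, the second path is shorter when $\delta$ is small. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}(2)]
By Lemmas \ref{closed} and \ref{analytic}, the interior of $\cZ$ is both open and closed in $\cP'$. The fibers of $\mu\mapsto\lambda$ are connected, so each component of $\cP'$ is a union of whole fibers. By Lemma \ref{light}, no component is contained in $\cZ$. Hence $\cZ$ has empty interior. By Lemma \ref{analytic}, it is then locally contained in the zero set of a non-zero analytic function. So $\cZ$ is nowhere dense and has measure zero.

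The resonant parameters are the preimage of countably many hyperplanes under the submersion $\mu\mapsto\lambda$. They also form a meager set of measure zero. By Theorem \ref{product}, every integrable pendulum is either resonant or belongs to $\cZ$. This completes the proof.
\end{proof}

\begin{thebibliography}{CFL}

\bibitem[BN]{BN} S. V. Bolotin and P. Negrini, {\it A variational criterion for nonintegrability}, Russian J. Math. Phys. {\bf 5} (1997), 415--436.

\bibitem[BR]{BR} S. V. Bolotin and P. H. Rabinowitz, {\it A variational construction of chaotic trajectories for a Hamiltonian system on a torus}, Boll. Unione Mat. Ital. (8) {\bf 1-B} (1998), 541--570.

\bibitem[CFL]{CFL} X. Cabr\'e, E. Fontich and R. de la Llave, {\it The parameterization method for invariant manifolds I, II}, Indiana Univ. Math. J. {\bf 52} (2003), 283--328 and 329--360.

\bibitem[C]{C} C.-Q. Cheng, {\it A way to cross double resonance}, arXiv:1510.08754.

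\bibitem[D]{D} H. R. Dullin, {\it Melnikov's method applied to the double pendulum}, Z. Phys. B {\bf 93} (1994), 521--528.

\bibitem[I]{I} H. Ito, {\it Convergence of Birkhoff normal forms for integrable systems}, Comment. Math. Helv. {\bf 64} (1989), 412--461.

\bibitem[LU]{LU} L. M. Lerman and Ya. L. Umanskiy, {\it Four-dimensional integrable Hamiltonian systems with simple singular points (topological aspects)}, Transl. Math. Monogr. {\bf 176}, Amer. Math. Soc., 1998.

\bibitem[M]{M91} J. N. Mather, {\it Action minimizing invariant measures for positive definite Lagrangian systems}, Math. Z. {\bf 207} (1991), 169--207.

\bibitem[Mo]{Mo} J. Moser, {\it Finitely many mass points on the line under the influence of an exponential potential -- an integrable system}, Lecture Notes in Phys. {\bf 38}, Springer, 1975, 467--497.

\bibitem[Sa]{Sa} V. Salnikov, {\it Integrability of the double pendulum -- the Ramis' question}, arXiv:1303.4904.

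\bibitem[Sc]{Sc} I. Schur, {\it Gleichungen ohne Affekt}, Sitzungsber. Preuss. Akad. Wiss. Phys.-Math. Kl. (1930), 443--449.

\bibitem[SS]{SS} T. Stachowiak and W. Szumi\'nski, {\it Non-integrability of restricted double pendula}, Phys. Lett. A {\bf 379} (2015), 3017--3024; arXiv:1511.01850.

\bibitem[TS]{TS} D. V. Turaev and L. P. Shilnikov, {\it On Hamiltonian systems with homoclinic curves of a saddle}, Soviet Math. Dokl. {\bf 39} (1989), 165--168.

\bibitem[Z1]{Z1} N. T. Zung, {\it Symplectic topology of integrable Hamiltonian systems, I: Arnold--Liouville with singularities}, Compositio Math. {\bf 101} (1996), 179--215.

\bibitem[Z2]{Z2} N. T. Zung, {\it Convergence versus integrability in Birkhoff normal form}, Ann. of Math. {\bf 161} (2005), 141--156.

\end{thebibliography}

\end{document}
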